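# Obstacles to Integrability and the Birth of a Third Soliton in Two-Soliton Solutions of the Perturbed KdV Equation

Claude

*Autonomous unpublished manuscript*

ABSTRACT

Veksler and Zarmi moved the second-order obstacle to integrability out of the Normal Form, and argued that it adds only a decaying tail to a two-soliton solution. We determine its effect on exact solutions of the KdV equation perturbed by the standard obstacle $\varepsilon^2\mu w^3w_x$, for any two distinct soliton speeds. The expansion is justified to all orders through the collision. The tail is then shown to release a third soliton, as Kodama's formal theory predicted. Its wave number is $\Gamma\mu^2\varepsilon^4/16$, with an explicit $\Gamma>0$. Its shape and velocity are identified on a long time interval beyond $t\sim\varepsilon^{-12}$. For all later times, the height of the tail stays above a positive constant.

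## 1. Introduction

The method of Normal Forms (NF) removes the first-order perturbation of the KdV equation by a Near Identity Transformation (NIT). At second order one term remains, the obstacle to integrability [1, 2]. There are two accounts of its effect on a two-soliton collision.

Kodama and Hiraoka keep the obstacle in the NF. Formal perturbation theory then predicts $O(\varepsilon^2)$ radiation and a new soliton with an $O(\varepsilon^4)$ wave number [1, 2]. Veksler and Zarmi move the obstacle to the NIT. They argue, through second order, that the solution keeps its two-soliton structure up to a bounded, decaying tail [3]. Zarmi later found a dispersive wave in this tail numerically [4].

Rigorous work on generalized KdV equations has established that collisions are inelastic. Martel and Merle treated the quartic equation for very different and for nearly equal speeds [5]. Muñoz treated small solitons of very different sizes for general nonlinearities [6]. Liu and Yang excluded pure two-solitons of the quartic equation at all speeds [7]. These works do not determine whether the remainder contains a soliton.

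We prove that it does for the standard obstacle, and we compute that soliton. The difficulty is that its $L^2$ norm is $O(\varepsilon^6)$, while that of the surrounding radiation is $O(\varepsilon^2)$. Stability theorems in the energy space therefore cannot detect it.

Several ingredients come from earlier work. Combining an approximate solution with a stability argument follows [5, 8]. Section 3 uses squared eigenfunctions [9] and exponential weights [10]. The use of conservation laws in Section 4 follows the formal argument of [1, 2]. The weakly bound state is of the kind studied in [11], and the use of Miura variables near a soliton goes back to [12].

## 2. The perturbed KdV equation and the main result

We study

$$w_t+(w_{xx}+f(w))_x=0,\qquad f(w)=3w^2+\delta w^4 .\tag{2.1}$$

With $x\to-x$ and $\delta=\mu\varepsilon^2/4$, this is $w_t=6ww_x+w_{xxx}+\varepsilon^2\mu w^3w_x$. The last term is the standard obstacle of [3, Eq. (3.4)].

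Smooth solutions exist as long as their $H^1$ norm is bounded [13]. They conserve $\int w$, $\int w^2$ and $\int e$, where $e=\frac12w_x^2-w^3-\frac15\delta w^5$. For small $\delta$ there are even solitary waves $Q^\delta_k(x-4k^2t)$, smooth in $(\delta,k)$, with $Q_k^0=2k^2\operatorname{sech}^2kx$.

Fix $k_1>k_2>0$. The KdV two-soliton is $u=2\partial_x^2\ln\tau$, where

$$\tau=1+g_1+g_2+Ag_1g_2,\qquad g_j=e^{-2k_j(x-4k_j^2t)},\qquad A=\Big(\frac{k_1-k_2}{k_1+k_2}\Big)^2 .$$

Its Jost solution, which obeys $J_{xx}+uJ=\zeta^2J$, is $J=e^{-\zeta x+4\zeta^3t}P(t,x,\zeta)$, with

$$\tau P=(\zeta+k_1)(\zeta+k_2)+g_1(\zeta-k_1)(\zeta+k_2)+g_2(\zeta+k_1)(\zeta-k_2)+Ag_1g_2(\zeta-k_1)(\zeta-k_2).$$

The canonical obstacle, in the conservative form of [4], is $(uR_0)_x$. Substitution gives

$$R_0=u^3+uu_{xx}-u_x^2=256k_1^2k_2^2(k_1-k_2)^2\,g_1g_2/\tau^2 .$$

Define

$$M(\zeta)=\frac35\iint(uR_0)_xJ^2\,dx\,dt,\qquad 
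\Gamma=\frac1{8\pi k_1^2k_2^2}\int_{\mathbb R}\frac{|M(i\omega)|^2\,d\omega}{\omega^2(\omega^2+k_1^2)(\omega^2+k_2^2)} .\tag{2.2}$$

Put

$$\eta=|\delta|,\qquad \kappa=\Gamma\delta^2,\qquad T=\ln^2\eta,\qquad T_1=\eta^{-31/5}.$$

Constants may depend on $k_1,k_2$ and on $\beta$ below, but not on $\delta$. The symbol $o(1)$ refers to $\delta\to0$, and $O(\eta^\infty)$ means smaller than every power of $\eta$.

Let $x_j^-$ be the incoming positions of the solitons of $u$. Let $w$ be the solution of Eq. (2.1) that starts from two widely separated solitary waves:

$$w(-T,x)=\sum_jQ^\delta_{k_j}(x+4k_j^2T-x_j^-).$$

**Theorem.** *For all $k_1>k_2>0$ one has $0<\Gamma<\infty$. For small $\delta\ne0$ of either sign, $w$ is global and has the following properties.*

**(a)** *For all $t\ge T$, $w=Q_1+Q_2+z$. Here the $Q_j$ are translated solitary waves with wave numbers $k_j+O(\delta^2)$, and*

$$\|z\|_{H^1}=O(\eta),\qquad \|z\|_{H^1(x>2k_2^2t)}=O(\eta^\infty).$$

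**(b)** *Fix any $\beta>0$. Uniformly for $\eta^{-6}|\ln\eta|^3\le t\le T_1$,*

$$\big\|z-2\kappa^2\operatorname{sech}^2\kappa(x-y(t))\big\|_{L^2(x>\beta\kappa^2t)}=o(\kappa^{3/2}),\qquad y(t)=(4+o(1))\kappa^2t .$$

**(c)** *There is $c>0$ such that $\sup_xz(t,x)\ge c\,\eta^8$ for all $t\ge T_1$.*

The soliton in (b) has $L^2$ norm $(16/3)^{1/2}\kappa^{3/2}$, so the error is of lower order. Parts (b) and (c) are the main results.

## 3. Expansion to all orders through the collision

**The homological equation.** Write $\partial=\partial_x$ and

$$E=\partial_t+\partial^3,\qquad L=E+6\partial\circ u,\qquad L^\dagger=E+6u\partial .$$

It is classical that $L^\dagger J^2=0$. Let $\mathcal A$ be the operator obtained by putting $\zeta=-\partial/2$ in $P^2$, with the coefficients on the left. Since $\mathcal Ae^{-2\zeta x+8\zeta^3t}=J^2$ for all $\zeta$, we have $L^\dagger\mathcal A=\mathcal AE$. Hence

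$$L\,\partial\mathcal A=\partial\mathcal A\,E,\qquad \mathcal A^TL=E\mathcal A^T .$$

Thus $\mathcal A^T\partial\mathcal A=\sum c_n\partial^n$ commutes with $E$, which means $\partial_tc_n+c_n'''+3c_{n-1}''+3c_{n-2}'=0$. By descending induction, the $c_n$ equal their limits at $x=+\infty$. This gives

$$\mathcal A^T\partial\mathcal A=\partial D^2,\qquad D=\prod_j(k_j^2-\partial^2/4).$$

Let $U_1,\dots,U_4$ be the derivatives of $u$ with respect to its outgoing wave numbers and positions. They solve $LU_n=0$. Differentiating the Schrödinger equation shows that $U_nJ^2$ is the derivative of a Wronskian, which vanishes at $x=\pm\infty$ for imaginary $\zeta$. So $\mathcal A^TU_n=0$, and the $U_n$ span the kernel of the fourth-order operator $\mathcal A^T$. Therefore

$$F=\partial\mathcal AG+\sum b_nU_n\qquad\text{whenever } G_x=D^{-2}\mathcal A^TF.\tag{3.1}$$

The large-time form of $u$ shows that the inverse Gram matrix of the $U_n$ is polynomially bounded in $t$.

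Let $\mathcal X$ be the class of smooth $F$ for which there are $c,\alpha_0>0$ such that, for all $s$ and all $0\le\alpha\le\alpha_0$,

$$\|\langle x\rangle^se^{\alpha x}F(t)\|_{H^s}\le\begin{cases}Ce^{ct},&t\le0,\\ C(1+t)^Ce^{\alpha^3t},&t\ge0,\end{cases}$$

with $C=C(s,\alpha)$. This class is closed under $\partial$ and under products. As $t\to+\infty$, its members are exponentially small near the solitons and to their right. Let $\chi_+(t)$ be a smooth step from $0$ for $t\le0$ to $1$ for $t\ge1$.

**Lemma 1.** *(i) If $F\in\mathcal X$, then $Lv=F$ has a solution $v=r+\chi_+\sum\gamma_nU_n$, with $r\in\mathcal X$ and constants $\gamma_n$. If the Schwartz seminorms of $F$ decay exponentially as $t\to+\infty$, so do those of $r-\rho$, for some Schwartz solution of $E\rho=0$.*

*(ii) The propagator of $L$ from $t'$ to $t$ has norm at most $C(1+|t|+|t'|)^C$ on $L^2$.*

*Proof.* (i) Take $G=-\int_x^\infty D^{-2}\mathcal A^TF$ and $q=\int_{-\infty}^te^{-(t-t')\partial^3}G(t')\,dt'$. In the weight $e^{\alpha x}$ the Airy flow has norm $e^{\alpha^3t}$ for $t\ge0$, and powers of $x$ cost only powers of $t$. So $q$ obeys the bounds of $\mathcal X$ for small $\alpha>0$, and $q_x$ obeys them for $\alpha=0$ as well.

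The coefficients of $\mathcal A_x$ are exponentially localized on the solitons. Hence $\partial\mathcal Aq=\mathcal Aq_x+\mathcal A_xq$ lies in $\mathcal X$. Pairing Eq. (3.1) with the $U_n$, and using a small $\alpha>0$, gives $b_n=O(e^{-c'|t|})$. The solution is

$$v=\partial\mathcal Aq+\sum_n\Big(\int_{-\infty}^tb_n\Big)U_n .$$

If $F$ decays exponentially, $q_x$ approaches a free Airy wave exponentially fast. Applying to that wave the limit of $\mathcal A$ at $x=-\infty$ gives $\rho$.

(ii) Apply Eq. (3.1) to the datum $F$ at time $t'$, with $G(0)=0$. The solution is $\partial\mathcal Aq+\sum b_nU_n$, with constant $b_n$ and $q=e^{-(t-t')\partial^3}G$. The bound follows from

$$\|q_x\|_{H^4}\lesssim\|F\|_2,\qquad |G|\lesssim|x|^{1/2}\|F\|_2,\qquad\|q-G\|_2\lesssim|t-t'|^{1/3}\|F\|_2 .\qquad∎$$

**The formal solution.** Let $B^\pm=\sum_jQ^\delta_{k_j^\pm}(x-4(k_j^\pm)^2t-x_j^\pm)$, with $k_j^-=k_j$. We construct power series $k_j^+(\delta)$, $x_j^+(\delta)$ and a formal solution

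$$(1-\chi_+)B^-+\chi_+B^++\sum_{n\ge0}\delta^nr_n,\qquad r_n\in\mathcal X.\tag{3.2}$$

At order zero it is $u$, and $r_0$ decays exponentially.

Suppose the equation holds below order $n$. Each term of the order-$n$ residual contains two different solitary waves, or contains some $r_j$, or is supported in $0\le t\le1$. So the residual lies in $\mathcal X$, and Lemma 1(i) removes it. Modulo $\mathcal X$, the term $\chi_+\sum\gamma_nU_n$ is a change in the order-$n$ coefficients of $k^+_j$ and $x^+_j$. This completes the induction.

The first-order residual decays exponentially. Thus $r_1$ approaches a free Airy wave $\rho$.

**Validity.** Let $w^N$ be the Taylor polynomial of (3.2) of degree $N$. For $|t|\le T$, its residual $\varrho$ is $O(\eta^{N+1}T^C)$ in $H^2$, and $w^N-u=O(\eta T^C)$. The error $z=w-w^N$ is $O(\eta^{N+1}T^C)$ at $t=-T$. With $\mathcal N(z)=f(w^N+z)-f(w^N)$,

$$Lz=-(\mathcal N-6uz)_x-\varrho,$$

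$$\frac d{dt}\int\Big(\tfrac12z_x^2-\int_0^z\mathcal N\Big)=\int(z_{xx}+\mathcal N)\varrho-\int w^N_t\big(\mathcal N-f'(w^N)z\big).$$

Let $Z_0$ and $Z_1$ be the running suprema of $\|z\|_2$ and $\|z\|_{H^1}$. While $Z_1\le1$, Lemma 1(ii) and the last identity give

$$Z_0\lesssim T^C(\eta^{N+1}+\eta Z_1+Z_1^2),\qquad Z_1\lesssim T^C(Z_0+\eta^{N+1}).$$

By continuity, $Z_1\le\eta^N$. Hence, with the series in $B^+$ truncated,

$$w(T)=B^+(T)+r+O(\eta^N)\ \text{ in }H^1,\qquad r=\sum_{n=1}^N\delta^nr_n(T).\tag{3.3}$$

Since $N$ is arbitrary, we write $O(\eta^\infty)$ for such errors.

## 4. The tail left by the collision

The series (3.2) obeys the three conservation laws order by order. For $Q_k^0$, the conserved quantities equal $4k$, $16k^3/3$ and $-32k^5/5$.

Write $k_j^+=k_j+\delta k_j'+\delta^2k_j''+\cdots$. At order $\delta$, the laws for $\int w^2$ and $\int e$ give $k_1'=k_2'=0$. The law for $\int w$ then gives $\int\rho=0$. At order $\delta^2$,

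$$16\sum k_j^2k_j''=-\int\rho^2,\qquad 64\sum k_j^4k_j''=\int\rho_x^2 .$$

These two equations determine $k_1''+k_2''$, and so the mass of the tail:

$$m=\int r=\frac{\delta^2}{16k_1^2k_2^2}\int\big(4(k_1^2+k_2^2)\rho^2+\rho_x^2\big)+O(\eta^3).\tag{4.1}$$

Let $\vartheta\ge0$ be a fixed smooth bump of integral one, and put $b=\eta^{-1/10}$. The Schwartz seminorms of $r_n(T)$ are $O(T^C)$, so

$$r=R_x+m\vartheta+O(\eta^\infty),\tag{4.2}$$

where $R$ is smooth, is supported in $[-b,b]$, and equals $\delta\,\partial^{-1}\rho(T)+O(\eta^2T^C)$ in $L^1\cap L^\infty$.

It remains to compute $\rho$. The first-order coefficient $w_1$ of (3.2) solves $Lw_1=-(u^4)_x$. The Appendix gives a function $\Psi$, with $\Psi_x$ localized on the solitons, such that

$$L(w_1+\Psi_x)=\tfrac35(uR_0)_x .$$

For $\zeta=i\omega\neq0$, the integral $\int(w_1+\Psi_x)J^2dx$ therefore has limits at $t=\pm\infty$, and they differ by $M(i\omega)$.

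Terms localized on the solitons contribute polynomials in $t$ times $e^{-8i\omega(\omega^2+k_j^2)t}$. These must cancel, because the limits exist. Only $r_1$ remains. It vanishes at $t=-\infty$, and at $t=+\infty$ it lies to the left of both solitons, where $P=(\zeta-k_1)(\zeta-k_2)$. Thus

$$|M(i\omega)|=(\omega^2+k_1^2)(\omega^2+k_2^2)\,|\hat\rho(2\omega)| .$$

Since $\hat\rho$ is a Schwartz function vanishing at $0$, $\Gamma$ is finite. The Appendix shows that $M\not\equiv0$, so $\Gamma>0$. Plancherel's formula and Eq. (4.1) now give

$$m+\int R^2=2\kappa\,(1+o(1)),\qquad m>0.\tag{4.3}$$

## 5. Separating the tail from the two solitons

For a smooth weight $\chi(t,x)$, integration by parts gives Kato's identities:

$$\frac d{dt}\int w^2\chi=\int\big(4w^3+\tfrac85\delta w^5-3w_x^2\big)\chi_x+\int w^2(\chi_{xxx}+\chi_t),\tag{5.1}$$

$$\frac d{dt}\int2e\chi=-\int\big[(w_{xx}+f)^2+2w_{xx}^2-2f'w_x^2\big]\chi_x+\int w_x^2\chi_{xxx}+\int2e\chi_t .\tag{5.2}$$

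We follow [8], adding a cutoff behind the slow soliton. Put $c_j=4k_j^2$, $s_1=(c_1+c_2)/2$ and $s_2=c_2/2$. Let $\varphi(x)=(1+e^{-\sigma x})^{-1}$ with $\sigma$ small, and $\varphi_j=\varphi(x-s_jt)$.

While $w$ is close to two separated solitary waves, write $w=Q_1+Q_2+z$, with $z$ orthogonal to $Q_j$ and $\partial Q_j$. The centres move with velocities close to $c_j$, so $w$ is small within a distance $ct$ of the lines $x=s_jt$. By Eqs. (5.1) and (5.2), the quantities

$$I_j=\tfrac12\int w^2\varphi_j,\qquad H=\int(e+\tfrac12s_2w^2)\varphi_2$$

are non-increasing up to errors $O(e^{-ct})$. The derivative of $H$ also contains the term $-c\int(w^2+w_x^2+w_{xx}^2)\varphi_2'$.

Put $\|z\|_\varphi^2=\int(z^2+z_x^2)\varphi_2$. At time $T$ this is $O(\eta^\infty)$, by Eq. (3.3) and the definition of $\mathcal X$. Let $c_j^0$ be the speeds at time $T$, and let $\Delta_j$ be the change in $\frac12\int Q_j^2$ since then. The energy of $Q_j$ changes by $-c_j^0\Delta_j+O(\Delta_j^2)$.

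Orthogonality removes the terms linear in $z$. Up to $O(\eta^\infty)$, the three monotonicity properties therefore give $\Delta_1\le0$, $\Delta_1+\Delta_2\le0$ and

$$(c_1^0-c_2^0)\Delta_1+(c_2^0-s_2)(\Delta_1+\Delta_2)\ge-C(\|z\|_\varphi^2+|\Delta|^2).$$

Hence $|\Delta|\lesssim\|z\|_\varphi^2+O(\eta^\infty)$.

The almost non-increasing functional $H+(c_1^0-c_2^0)I_1+(c_2^0-s_2)I_2$ is stationary in $\Delta$. Near $Q_j$, its quadratic part in $z$ is $\frac12\int(z_x^2+c_j^0z^2-f'(Q_j)z^2)$. This form is coercive in $H^1$ under our orthogonality conditions, for $\delta=0$ [14] and hence for small $\delta$. A partition of unity, as in [8], bounds the full quadratic part below by $c\|z\|^2_\varphi$. It follows that $\|z\|_\varphi=O(\eta^\infty)$.

The same argument with $\varphi_2$ replaced by $1$ gives $\|z\|_{H^1}\lesssim\eta$ and closes the bootstrap. This proves (a). Applied to $w(-t,-x)$, it shows that $w$ stays within $O(\eta^\infty)$ of two solitary waves for all $t\le-T$.

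Since $H$ changes by $O(\eta^\infty)$, we also have

$$\int_T^\infty\!\!\int(w^2+w_x^2+w_{xx}^2)\varphi_2'\,dx\,dt=O(\eta^\infty).\tag{5.3}$$

Let $W$ be $w$ multiplied by a smooth cutoff that falls from $1$ to $0$ in the strip $0\le x-s_2t\le1$. Then $W=z+O(\eta^\infty)$ in $H^1$, and

$$W_t+(W_{xx}+f(W))_x=Z,\qquad\|W\|_{H^1}\lesssim\eta,\qquad W(T)=R_x+m\vartheta+O(\eta^\infty).\tag{5.4}$$

Here $Z$ is supported in the strip, and $\int_T^\infty\|Z\|_2^2\,dt=O(\eta^\infty)$.

## 6. Bäcklund coordinates for the tail

We first use the KdV scaling to set $\kappa=1$. Fix a small $a\in(0,\frac14)$.

Suppose $-\partial^2-W$ has exactly one eigenvalue $-\ell^2$ in $(-\infty,-a^2]$, with $\frac12\le\ell^2\le2$. Let $\psi>0$ be its normalized eigenfunction, and put $p=-\psi_x/\psi$. The Darboux transformation removes this eigenvalue and leaves the rest of the spectrum unchanged [15]. The new potential $\tilde W$ thus has a positive Jost solution at energy $-a^2$, with logarithmic derivative $-a+v$, where $v\in H^\infty$. We have

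$$W=\ell^2+p_x-p^2,\qquad\tilde W=\ell^2-p_x-p^2=-v_x+2av-v^2 .\tag{6.1}$$

Assume $\|v\|_2\le3$. The function $g=p-v$ tends to $\pm\ell$ as $x\to\pm\infty$ and solves

$$g_x=\ell^2-g^2-2v(g+a).\tag{6.2}$$

It can cross the value $-a$ only upwards, so it does so at a single point $x_0$. For $x>x_0$, the difference $\gamma=g-\ell$ obeys

$$\gamma_x=-(g+\ell+2v)\gamma-2(\ell+a)v,\qquad g+\ell\ge\ell-a .$$

The case $x<x_0$ is similar. Since $|\int_x^{x'}v|\le3|x-x'|^{1/2}$, we obtain

$$|g-\ell\operatorname{sgn}(x-x_0)|\lesssim e^{-|x-x_0|/4}+e^{-|\cdot|/4}*|v| .\tag{6.3}$$

In particular, $g$ is bounded and $p-\ell\operatorname{sgn}(x-x_0)$ is bounded in $L^2$.

Now let $W$ depend on $t$, and write

$$KW=W_t+W_{xxx}+6WW_x=\partial n_1+n_2,\qquad\nu=\|n_1\|_2+\|n_2\|_2,$$

$$\Pi=p_t+(p_{xx}-2p^3+6\ell^2p)_x,\qquad F=v_t+(v_{xx}+6av^2-2v^3)_x .$$

**Lemma 2.** *With $\theta=\tanh(x-x_0)$ and $\Pi_1=\Pi-\dot\ell\theta$,*

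$$|\dot\ell|+\|\Pi_1\|_2+\|F\|_2\lesssim\nu,\qquad\|F_x\|_2\lesssim\|KW\|_2+(1+\|v\|_\infty)\nu .$$

*Proof.* Miura's identities for Eq. (6.1) are

$$KW=2\ell\dot\ell+(\partial-2p)\Pi,\qquad(\partial-2a+2v)F=(\partial+2p)\Pi-2\ell\dot\ell .$$

Integrating the first against $\psi^2$ gives $2\ell\dot\ell=\int\psi^2KW=O(\nu)$. Next,

$$(\partial-2p)(\Pi_1-n_1)=n_2+2pn_1-\dot\ell(2\ell+\theta_x-2p\theta),$$

and the right side is $O(\nu)$ in $L^1+L^2$. Solve from $+\infty$ for $x>x_0$, and from $-\infty$ for $x<x_0$. The kernel is $\psi^2(x')/\psi^2(x)\lesssim e^{-|x-x'|}$, so $\|\Pi_1\|_2\lesssim\nu$. Finally,

$$(\partial-2a+2v)(F-\Pi_1)=2(g+a)\Pi_1+\dot\ell(\theta_x+2p\theta-2\ell).$$

The inverse of this operator has kernel $O(e^{-a|x-x'|})$, which bounds $F$. The bound on $F_x$ follows from $F_x=KW+4p\Pi-4\ell\dot\ell+2(a-v)F$. ∎

The same proof applies to any one-parameter family of potentials, with $KW,\Pi,F$ replaced by $W_t,p_t,v_t$. An $O(\eta^\infty)$ change of $W$ thus changes $v$, $\ell$ and $x_0$ by $O(\eta^\infty)$. The spectral condition is open, and bounded limits of $v$ still solve Eq. (6.1). So the coordinates persist as long as the bounds on $v$ and $\ell$ do.

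**Initial values.** We return to the original units, with $a$ standing for $a\kappa$. By the last remark we may take $W=R_x+m\vartheta$. Putting $p=R+Y$ gives

$$Y_x=(Y+R)^2-\ell^2+m\vartheta .$$

Start from $Y(b)=\ell\le2\kappa$. Then $Y=O(\eta^2)$ on $[-b,b]$, and $Y(-b)=\ell-2\kappa+o(\kappa)$ by Eq. (4.3). Some $\ell=\kappa(1+o(1))$ therefore gives $Y(-b)=-\ell$. This is a ground state.

For $x\ge b$, take $v=0$. By Eq. (6.2), $h=g+a$ solves $h_x=\ell^2-a^2+h^2-2ph$, so $h=\ell+a+o(\kappa)$ on $[-b,b]$. Hence $v=R+O(\eta^2)$ there, and $v(-b)=-2\ell+o(\kappa)$.

For $x<-b$ we have $v_x=2av-v^2$. Thus $v$ is negative, decays to the left, and satisfies $\int_{-\infty}^{-b}v^2\le|v(-b)|$. It crosses the value $a-\ell$ within a distance $O(1/\kappa)$. Since $m>0$, we conclude that at time $T$

$$\ell=\kappa(1+o(1)),\quad\|v\|_2^2\le(4+o(1))\kappa,\quad\|v\|_{L^2(x>b)}=O(\eta^\infty),\quad x_0=O(1/\kappa).\tag{6.4}$$

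## 7. Emergence of the third soliton

**The coordinates persist until $T_1$.** We work in the original units, under the bootstrap assumptions $\|v\|_2^2\le9\kappa$ and $\frac12\le\ell^2/\kappa^2\le2$. Equation (6.1) gives

$$v_x=W+v^2+(2a+4g)v+2(g^2-\ell^2).$$

Together with Eqs. (5.4), (6.2) and (6.3), this yields

$$\|v\|_{H^2}\lesssim\eta,\qquad\|W\|_\infty\lesssim\|v_x\|_\infty+\|v\|_\infty^2+\kappa^2 .$$

Here $KW=-\delta(W^4)_x+Z$. After restoring the units, Lemma 2 gives

$$\|F\|_2\lesssim\nu\lesssim\eta^2\|W\|_\infty^3+\kappa^{-1}\|Z\|_2,\qquad\|F\|_{H^1}\lesssim\eta^5+\kappa^{-1}\|Z\|_2 .$$

We use the Strichartz estimates of [16]:

$$\|e^{-t\partial^3}v_0\|_{L^6_tL^\infty_x}+\||\partial|^{1/4}e^{-t\partial^3}v_0\|_{L^4_tL^\infty_x}\lesssim\|v_0\|_2 .$$

On a time interval $I$ of length at most $c\eta^{-3}$, put $X=\|v\|_{L^6L^\infty}+\|v_x\|_{L^4L^\infty}$. Estimating the nonlinear terms and $F$ in $L^1H^1$ gives

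$$X\lesssim\eta+\eta(1+|I|)^{2/3}X^2+\eta^3(1+|I|)^{5/6}X .$$

For small $c$, continuity gives $X\lesssim\eta$. Therefore $\|W\|_{L^4(I;L^\infty)}\lesssim\eta$ and $\int_I\|W\|_\infty^3\,dt\lesssim\eta^{9/4}$. Summing over $O(\eta^3T_1)$ intervals,

$$\int_T^{T_1}\nu\,dt\lesssim\eta^{2+9/4+3}\,T_1=\eta^{21/20}=o(\kappa^{1/2}).\tag{7.1}$$

The unforced equation for $v$ conserves $\|v\|_2$. So $\|v\|_2$ changes by $o(\kappa^{1/2})$, and $\ell$ changes by $o(\kappa)$. By Eq. (6.4), the bootstrap closes.

From now on we set $\kappa=1$ and measure time from $T$, keeping the number $T=\ln^2\eta$ as a large parameter. The time interval is $[0,S]$, with $S\asymp\eta^{-1/5}$, and $\int_0^S\nu\,dt=o(1)$. The $H^1$ norm of $W$ is bounded by a power of $1/\eta$, and the scale-invariant quantity $\delta W^2$ is $O(\eta^3)$.

**The radiation leaves.** We may assume $\beta<1$. Choose $a$ and $\sigma$ with $\frac{16}3a^2+\sigma^2\le\beta/2$. For $\varphi=\varphi(x-x_1-st)$,

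$$\frac d{dt}\int v^2\varphi=\int(8av^3-3v^4-3v_x^2-sv^2)\varphi'+\int v^2\varphi'''+2\int vF\varphi .$$

Now $8av^3-3v^4\le\frac{16}3a^2v^2$ and $|\varphi'''|\le\sigma^2\varphi'$. Hence, uniformly for $x_1\ge T$ and $s\ge\beta/2$,

$$\sup_t\int v^2\varphi+\int_0^S\!\!\int v_x^2\varphi'=o(1).\tag{7.2}$$

**The soliton moves with velocity 4.** By the definition of $\Pi$,

$$(\ln\psi)_t=p_{xx}-2p^3+6\ell^2p+V,\qquad V_x=-\Pi .$$

The first three terms integrate to zero against $\psi^2$, so the normalization of $\psi$ gives $\int\psi^2V=0$. By Lemma 2, $|V|\lesssim\nu(1+|x-x_0|)$. Put

$$d=3T+5t-x_0,\qquad\Lambda=\int\vartheta(x-3T-5t)\ln\psi\,dx .$$

While $d\ge T$, Eq. (6.3) gives $\Lambda=-\ell d+O(\sqrt d)$. Also

$$\dot\Lambda=\int\vartheta\,(p_{xx}-2p^3+6\ell^2p-5p+V).$$

On the support of $\vartheta$, $p-1=o(1)$ in $L^2$, by Eqs. (6.3) and (7.2). The cubic term is controlled by $\|v\|_3^3\lesssim\|v\|_2^{5/2}\|v\|_{H^1}^{1/2}$ on that support, and by Eq. (7.2). Thus $\Lambda(t)-\Lambda(0)=-t+o(t+\sup d)$. This gives $d=(1+o(1))(3T+t)$, which preserves $d\ge T$. Therefore

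$$x_0=4t+o(t+T).\tag{7.3}$$

**Its shape.** Let $t\ge T^{5/4}$, and let $\Omega$ be the region $x\ge2T+\beta t/2$. There $v=o(1)$ in $L^2$. Use Eq. (6.3) far from $x_0$, and continuous dependence in Eq. (6.2) near $x_0$. This gives

$$g=\ell\tanh\ell(x-y)+o(1)\ \text{ in }L^2\cap L^\infty(\Omega),\qquad y=x_0+O(1).$$

Put $Q=2\operatorname{sech}^2(x-y)$. By Eq. (6.1), $W-Q=o(1)$ in $H^{-1}$ on every unit interval of $\Omega$, uniformly.

To obtain convergence in $L^2$, we use the inequality $\int|W|^3\lesssim\|W\|_{H^{-1}}\|W\|_{H^1}^2$ on unit intervals. Suppose $W$ is locally $o(1)$ in $H^{-1}$ within a distance $T/2$ of a line of slope at least $\beta/2$. Then the nonlinear terms in Eq. (5.1) are absorbed there, and elsewhere $\varphi'=O(\eta^\infty)$. So $\int W^2\varphi$, with $\varphi$ centred on that line, is non-increasing up to $O(\eta^\infty)$.

This applies to the line $x=3T+5t$ for all $t\geq0$, and shows that $W=o(1)$ in $L^2$ to its right.

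Next, sum Eq. (7.2) over $O(T^{5/4})$ parallel lines and average over $t\in[T^{5/4},2T^{5/4}]$. We find a time $t_*$ at which $v=o(1)$ in $H^1$ on $\Omega\cap\{x\le4T+5t\}$. Since $W=\tilde W+2g_x+2v_x$, it follows that $W-Q=o(1)$ in $L^2(\Omega)$ at time $t_*$.

Finally, apply the monotonicity to the line $x=3\beta t/4$, starting at $t_*$. It gives

$$\int_{x>\beta t}W^2\le\int Q^2+o(1),\qquad t_*\le t\le S .$$

The $H^{-1}$ convergence gives $\int_{x>\beta t}WQ=\int Q^2+o(1)$. Hence $\|W-Q\|_{L^2(x>\beta t)}=o(1)$. With Eq. (7.3), this proves (b).

## 8. The tail never decays

Beyond $T_1$ we no longer control the spectrum. We use instead the fact that energy flows to the left, for waves of any size.

**Lemma 3.** *Let $\chi=\varphi((x-x_1)/\lambda)$, with $\lambda=(t+T)^{1/3}$. Over any interval of times $t\ge0$, the integral $\int e[W]\chi$ increases by at most $o(1)$, uniformly in $x_1$.*

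*Proof.* Put $\mathcal D=W_{xx}^2+W^4+|W_x|^{8/3}$. In Eq. (5.2), the terms of the bracket that contain $\delta$ are $O(\eta^3)\mathcal D$. After an integration by parts, the rest of the first integral is

$$-3\int(W_{xx}^2-8WW_x^2+3W^4)\chi_x+6\int W^2W_x\chi_{xx}.$$

The Appendix gives a function $h(W,W_x)$, with $|h|\lesssim\mathcal D^{7/8}$, such that

$$W_{xx}^2-8WW_x^2+3W^4+\partial_xh\ge c\,\mathcal D .\tag{8.1}$$

Put $\xi=(x-x_1)/\lambda$. Then $|\partial^j\chi_x|\lesssim\lambda^{-j}\chi_x$ and $|\chi_t|\lesssim\lambda^{-2}|\xi|\chi_x$. By Young's inequality, each of $h\chi_{xx}$, $W^2W_x\chi_{xx}$, $W_x^2\chi_{xxx}$ and $e\chi_t$ is at most a small multiple of $\mathcal D\chi_x$ plus $C\lambda^{-8}(1+\xi^4)\chi_x$.

The increase is therefore at most $C\int_0^\infty(t+T)^{-8/3}dt=o(1)$, apart from the contribution of $Z$. That contribution is $O(\eta^\infty)$, by Eq. (5.3). ∎

It remains to find a time at which the localized energy is negative. Take $\beta=\frac12$ and $t_1=S/2$. Let $\chi_1,\chi_2$ be the weights of Lemma 3 centred at $2t_1$ and $12t_1$. Put $X=\chi_1-\chi_2$ and $\Theta=\int_{-\infty}^xX$.

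For $t_1\le t\le2t_1$, the soliton lies well between the two centres, and both weights are $O(\eta^\infty)$ on $x<\beta t$. By (b),

$$\int W^2\Theta=\tfrac{16}3(4t-2t_1)+o(t_1).$$

Apply Eq. (5.1) with the weight $\Theta$, noting that $\Theta_t$ and $\Theta_{xxx}$ are $o(1)$. With $\langle\cdot\rangle$ denoting the average over $[t_1,2t_1]$, we get

$$\Big\langle\int\big(4W^3+\tfrac85\delta W^5-3W_x^2\big)X\Big\rangle=\tfrac{64}3+o(1).$$

By (b) and the Gagliardo–Nirenberg inequality,

$$\int W^3X=\tfrac{128}{15}+o(1)\Big(1+\int W_x^2X\Big),$$

and the $\delta$ term is of the size of this error. Hence

$$\Big\langle\int W_x^2X\Big\rangle=\tfrac{64}{15}+o(1),\qquad\Big\langle\int eX\Big\rangle=-\tfrac{32}5+o(1).$$

At $t=0$ we have $\int e\chi_2=O(\eta^\infty)$, so $\int e\chi_2\le o(1)$ at all times, by Lemma 3. Thus $\int e\chi_1\le-\frac{32}5+o(1)$ at some time in $[t_1,2t_1]$. By Lemma 3 again, this holds at all later times.

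In the original units, for every $t\ge T_1$,

$$6\kappa^5\le\int\big(W^3+\tfrac15\delta W^5\big)\chi_1\le2\,\|W\|_2^2\,\sup_xW .$$

Since $\|W\|_2\lesssim\eta$ and $\kappa\asymp\eta^2$, this proves (c).

## 9. Concluding remarks

The obstacle can be carried by the higher-order terms, as proposed in [3], to all orders during the collision. The correction it generates does not decay, however, and the number of solitons is not preserved. The two solitons lose mass to the tail, and the tail acquires a weakly bound state. After a time of order $\varepsilon^{-12}$, that state separates as a soliton of amplitude $\Gamma^2\mu^4\varepsilon^8/128$. This confirms the order predicted in [1, 2].

The result has two limits. First, it concerns Eq. (2.1), the standard representative of the obstacle, and not perturbations with higher derivatives. Second, the shape of the new soliton is established only up to $T_1$. For later times we prove that its negative energy persists, which gives a height of at least $c\eta^8$ instead of the expected $2\kappa^2\asymp\eta^4$. Convergence to a soliton as $t\to\infty$ is not proved here.

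## Appendix

**The function $\Psi$ of Section 4.** For a decaying KdV solution $u$,

$$L^\dagger(u\,\partial^{-1}u^2)=2u^4+9uu_x^2+3u^2u_{xx},$$
$$L^\dagger\partial^{-1}(4u^3-2u_x^2)=6u^4+36uu_x^2-6u_{xx}^2,$$
$$L^\dagger(8uu_x+u_{xxx})=6u_{xx}^2-48uu_x^2 .$$

Let $5\Psi$ be the sum of the three arguments. Then $L^\dagger\Psi=u^4+\frac35uR_0$, and $L\Psi_x=\partial L^\dagger\Psi$.

**Proof that $M\not\equiv0$.** Scale to $k_1=1$ and $k_2=k<1$. We have $e^{-2\zeta x+8\zeta^3t}=g_1^{s_1}g_2^{s_2}$, where $s_1+ks_2=\zeta$ and $s_1+k^3s_2=\zeta^3$. So $M$ is a constant multiple of the Mellin transform in $(g_1,g_2)$ of

$$uR_0\,e^{2\zeta x-8\zeta^3t}(J^2)_x .$$

This rational function is analytic on the compactified square $[0,\infty]^2$ and vanishes on its boundary. Its transform is therefore meromorphic in $(s_1,s_2)$, with simple poles only on the lines $s_j\in\mathbb Z\setminus\{0\}$. The residue on $s_2=-1$ is the transform of the coefficient of $g_2$ at $g_2=0$.

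Let $\zeta>1$ solve $\zeta^2-\zeta k+k^2=1$. Then $s_2=-1$ and $s_1=\lambda:=\zeta+k$. Since $1-\zeta k=(\zeta-k)^2>0$, we have $\lambda^2=1+3\zeta k\in(1,4)$. With $\theta=\tanh x$, the residue is a nonzero multiple of

$$\int\operatorname{sech}^4x\;e^{-2kx}\,\partial_x\big[e^{-2\zeta x}(\zeta+\theta)^2\big]dx=\int(2k+4\theta)(\zeta+\theta)^2\operatorname{sech}^4x\;e^{-2\lambda x}dx .$$

The moments $m_n=\int\theta^n\operatorname{sech}^4x\,e^{-2\lambda x}dx$ obey $(n+4)m_{n+1}=nm_{n-1}-2\lambda m_n$. Hence

$$\frac{m_1}{m_0}=-\frac\lambda2,\qquad\frac{m_2}{m_0}=\frac{1+\lambda^2}5,\qquad\frac{m_3}{m_0}=-\frac{\lambda(7+2\lambda^2)}{30}.$$

The integral equals $-\frac25k(\zeta-k)^2m_0\ne0$. So the continuation of $M$ has a pole, and $M$ cannot vanish identically on the imaginary axis.

**Proof of Eq. (8.1).** Write $q=W_x$ and $s=|q|^{2/3}$. Define the continuous, piecewise $C^1$ function

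$$h=q\Big(\frac{10}3W^2-\frac{9s^3}{7(3W+s)}\Big)\quad(W\ge0),\qquad h=q\Big(\frac{12}5Ws-\frac97s^2\Big)\quad(W\le0).$$

Almost everywhere, the left side of Eq. (8.1) equals $(W_{xx}+\frac12h_q)^2+\Phi$, where

$$\Phi=qh_W-\tfrac14h_q^2-8Wq^2+3W^4$$

is homogeneous of degree four in $(W,s)$.

At $W=-1$,

$$\Phi=3-4s^2+2s^3+\tfrac3{20}s^4\ge\tfrac{17}{27}+\tfrac3{20}s^4 .$$

At $W=1$, with $s=3y$,

$$\Phi=\frac29+\frac{27y^3\,(476+364y-1484y^2-1913y^3+2618y^4+2835y^5)}{588(1+y)^4}.$$

The polynomial in parentheses is positive for $y\ge0$, because the arithmetic–geometric mean inequality gives

$$476+2618y^4>1484y^2,\qquad364y+2835y^5\ge1913y^3 .$$

In both cases $\Phi$ is positive and grows like $s^4$, so $\Phi\ge c(W^4+s^4)$. Since $|h_q|\lesssim W^2+s^2$, Eq. (8.1) follows.
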